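\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\CM}{\mathbb{C}}
\newcommand{\FM}{\mathbb{F}}
\newcommand{\HM}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Cubulated groups in hyperbolic space]{Convex cocompact actions of
cubulated hyperbolic groups and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every cubulated hyperbolic group acts convex cocompactly on a
real hyperbolic space of finite dimension. The construction also applies to
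complex hyperbolic space. There it yields convex cocompact representations,
with nonzero K\"ahler class, of the fundamental groups of some closed real
hyperbolic manifolds of dimensions $3$ and $4$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{dfwz}, Douba, Fl\'echelles, Weisman and Zhu showed that a word
hyperbolic group has an Anosov representation if it is \emph{cubulated}, that
is, if it acts properly and cocompactly on a CAT(0) cube complex. Anosov
representations are the higher rank counterpart of convex cocompact actions on
hyperbolic spaces. To our knowledge, it has remained open whether rank one
suffices. We show here that it does, with control of the K\"ahler class in the
complex case, and we draw some geometric consequences.

\medskip

Let $\FM$ be $\RM$ or $\CM$. We denote by $\FM^{m,1}$ the space $\FM^{m+1}$
with a Hermitian form of signature $(m,1)$, linear in the first variable, and
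by $U(m,1;\FM)$ its isometry group. A vector $v$ is \emph{negative} if
$\ps vv<0$. The hyperbolic space $\HM^m_\FM$ is the set of negative lines,
with
\[ \cosh d([v],[w])=|\ps vw| \quad\text{when}\quad \ps vv=\ps ww=-1 . \]
An isometric action of a finitely generated group $\Gamma$ on $\HM^m_\FM$ is
\emph{convex cocompact} if it is proper, and cocompact on some nonempty
invariant closed convex set. Equivalently, its orbit maps are quasi-isometric
embeddings. If $\FM=\CM$, integration of the K\"ahler form over geodesic
triangles with vertices in an orbit defines the \emph{K\"ahler class}
$\kappa(\rho)\in H^2(\Gamma;\RM)$ of a representation $\rho$.

Our theorem starts from a representation which may be very far from faithful,
and unfolds it.

\begin{theo}\label{main}
Let $\Gamma$ be a hyperbolic group acting properly and cocompactly on a
$\mathrm{CAT}(0)$ cube complex $X$. Let $\rho_0:\Gamma\to U(p,1;\FM)$,
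$p\geqslant 0$, be a representation under which the stabilizer of each
hyperplane of $X$ fixes a negative vector. Then there are an integer $m$ and a
representation $\rho:\Gamma\to U(m,1;\FM)$ whose action on $\HM^m_\FM$ is
faithful and convex cocompact, and which satisfies
$\kappa(\rho)=\kappa(\rho_0)$ if $\FM=\CM$.
\end{theo}

The dimension $m$ depends on the indices of subgroups provided by
separability, and we obtain no useful bound for it.

\medskip

The trivial representation always satisfies the hypothesis. This gives the
first application.

\begin{cor}\label{cor:real}
Every cubulated hyperbolic group is isomorphic to a convex cocompact group of
isometries of $\HM^m_\RM$ for some $m$. In particular, it acts properly and
cocompactly on a proper $\mathrm{CAT}(-1)$ space.
\end{cor}

There is no need to pass to a subgroup of finite index. The corollary applies
to finitely presented $C'(1/6)$ groups \cite{wise}, to random groups at density
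less than $1/6$ \cite{ow}, to hyperbolic free-by-cyclic groups \cite{hagen},
and to hyperbolic Coxeter groups \cite{nr}.

The second application concerns complex hyperbolic manifolds. For a closed
surface group, the K\"ahler class is the Toledo invariant, and Goldman,
Kapovich and Leeb \cite{gkl} constructed convex cocompact representations for
which it is neither zero nor maximal. For closed real hyperbolic manifolds of
higher dimension, nontrivial examples have been obtained by deforming the
totally real representation, as in \cite{clt}. The K\"ahler class of such a
deformation vanishes.

\begin{cor}\label{cor:complex}
For $n=3$ and $n=4$, there are a closed real hyperbolic $n$-manifold $M$ and a
faithful convex cocompact representation $\pi_1(M)\to PU(m,1)$ with nonzero
K\"ahler class. The quotient is a complex hyperbolic manifold homotopy
equivalent to $M$ whose first Chern class is not torsion. The representation
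cannot be deformed to one preserving a totally real totally geodesic subspace.
\end{cor}

We do not know whether this holds for $n\geqslant5$. What our method lacks
there is a suitable $\rho_0$.

\medskip

Let us compare these statements with earlier constructions. The closest result
in rank one that we know is due to Kapovich \cite{kapovich}, who found convex
cocompact actions on real hyperbolic spaces for hyperbolic polygons of finite
groups with an even number, at least six, of sides. For general cubulated
hyperbolic groups, the work of Agol \cite{agol} and Haglund--Wise \cite{hw}
gives a virtual embedding in a right-angled Coxeter group, and \cite{dfwz} uses
reflection representations of the latter. Such representations usually have
higher rank. Even for a hyperbolic right-angled Coxeter group, the construction
of Danciger, Gu\'eritaud and Kassel \cite{dgk} takes values in some $O(p,q)$.
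Moreover, some hyperbolic Coxeter groups are not reflection groups of any real
hyperbolic space \cite{ft}.

We borrow from \cite{hw,dfwz} the idea of attaching a reflection to each
hyperplane, which may also be seen as a form of bending \cite{jm}. For a tree,
the outcome is locally the embedding of Burger, Iozzi and Monod \cite{bim}. The
difficulty is to make the mirrors of crossing hyperplanes orthogonal while
keeping a single negative direction. We do this by adding one positive
direction for each member of a family of trees of hyperplanes, which we call
clusters. Hyperbolicity implies that few pairs of hyperplanes met by a geodesic
share a cluster, so that these corrections do not prevent orbits from escaping
at linear speed.

\medskip

Section 2 contains the construction and the proof of Theorem \ref{main}. In
Section 3 we exhibit a representation $\rho_0$ for two right-angled polytopes,
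and then derive the corollaries.

\section{Construction of the representation}

We begin with some notation. Distances in $X$ are measured in the
$1$-skeleton, and geodesics are edge paths. This graph is uniformly locally
finite and its geodesic triangles are $\delta$-slim for some integer
$\delta\geqslant1$. Let $\cH$ be the set of hyperplanes. The \emph{carrier}
$N(H)$ of $H\in\cH$ is the set of endpoints of the edges dual to $H$, and
$d(H,H')$ is the distance between the carriers. Two hyperplanes \emph{cross} if
they are dual to adjacent sides of a square, in which case their carriers meet.

We use the following standard facts \cite{sageev,chepoi}. The edges of a
geodesic are dual to distinct hyperplanes. Carriers are convex. Any three
vertices have a \emph{median}, a vertex which lies on a geodesic between each
two of them.

By the hypothesis on $\rho_0$, we may choose vectors $\tau_H\in\FM^{p,1}$ with
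\[ \ps{\tau_H}{\tau_H}=-1,\qquad \tau_{\gamma H}=\rho_0(\gamma)\tau_H . \]
Crossing pairs form finitely many $\Gamma$-orbits, so there is
$\lambda\geqslant1$ such that $|\ps{\tau_H}{\tau_{H'}}|\leqslant\lambda$
whenever $H$ and $H'$ cross. Let $h\geqslant1$ bound the number of hyperplanes
whose carrier comes within distance $3\delta$ of any one vertex. We set
\[ \ell=10^8\lambda^2h^2\delta . \]

The only deep result we need is the following, from
\cite[Theorem 1.1 and Corollary 1.2]{agol} and \cite{hw}. It is elementary for
virtually cyclic groups.

\begin{theo}[Agol, Haglund--Wise]\label{th:sep}
Every quasiconvex subgroup $Q$ of a cubulated hyperbolic group $\Gamma$ is
separable: if $g\notin Q$, there is a normal subgroup $\Gamma'$ of finite index
in $\Gamma$ such that $g\notin\Gamma'Q$.
\end{theo}

It will be used twice, in the following form.

\begin{lem}\label{lem:sep}
Let $\mathcal Y$ be a $\Gamma$-set, and let $Y\mapsto N(Y)$ assign
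equivariantly to each of its elements a nonempty quasiconvex set of vertices.
Assume that each vertex lies in $N(Y)$ for only finitely many $Y$. Then for
every $R$ there is a normal subgroup $\Gamma'$ of finite index such that
$d(N(Y),N(Y'))>R$ whenever $Y\neq Y'$ lie in the same $\Gamma'$-orbit.
\end{lem}

\begin{proof}
The pairs $(Y,x)$ with $x\in N(Y)$ form finitely many $\Gamma$-orbits. Hence
$\Stab(Y)$ has finitely many orbits in $N(Y)$, and is a quasiconvex subgroup.
The pairs $(Y,gY)$ with $gY\neq Y$ and $d(N(Y),N(gY))\leqslant R$ also form
finitely many orbits. For a representative of each, Theorem \ref{th:sep} gives
a normal subgroup of finite index no element of which takes $Y$ to $gY$. By
normality, the same holds for all translates of this pair. We take the
intersection of these subgroups.
\end{proof}

Apply the lemma to $\cH$ with $R=\ell$, and call the resulting subgroup
$\Gamma_0$. The \emph{colour} of a hyperplane is its $\Gamma_0$-orbit. Thus
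\begin{equation}\label{eq:colour}
d(H,H')>\ell\quad\text{if $H\neq H'$ have the same colour.}
\end{equation}
The \emph{crossing graph} has vertex set $\cH$ and one edge for each crossing
pair. The ends of an edge have different colours. The next lemma is a cubical
version of the usual combination argument for quasiconvex subgroups (compare
\cite{gitik}).

\begin{lem}\label{lem:chain}
Let $H_0,\dots,H_q$ be a path without backtracking in the crossing graph, using
at most two colours. Then every vertex of a geodesic from $N(H_0)$ to $N(H_q)$
lies within distance $3\delta$ of some $N(H_a)$. If $q\geqslant2$, then
$H_0\neq H_q$.
\end{lem}

\begin{proof}
Let $z_0\in N(H_0)$ and $z_{q+1}\in N(H_q)$ be the ends of the geodesic. For
$1\leqslant a\leqslant q$, choose $z_a\in N(H_{a-1})\cap N(H_a)$ so as to
minimize $\sum_{a=0}^q d(z_a,z_{a+1})$. Join $z_a$ to $z_{a+1}$ by a geodesic
$\sigma_a$. Its vertices lie in $N(H_a)$.

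By convexity, the median of $z_{a-1},z_a,z_{a+1}$ lies in
$N(H_{a-1})\cap N(H_a)$. Replacing $z_a$ by this median cannot decrease the
sum, so $\sigma_{a-1}\sigma_a$ is a geodesic. For $0<a<q$, the segment
$\sigma_a$ joins $N(H_{a-1})$ to $N(H_{a+1})$, and has length greater than
$\ell$ by \eqref{eq:colour}. Therefore every subpath of
$\sigma=\sigma_0\cdots\sigma_q$ of length at most $\ell$ is a geodesic.

Since $\ell>8\delta$, the theorem on local geodesics
\cite[Theorem III.H.1.13]{bh} applies: a geodesic with the same ends as
$\sigma$ lies in the $3\delta$-neighbourhood of $\sigma$, and $\sigma$ lies in
its $2\delta$-neighbourhood. This proves the first assertion. If $q\geqslant2$
and $H_0=H_q$, take $z_0=z_{q+1}$. Then $\sigma$ has diameter at most
$4\delta$, although it contains the geodesic $\sigma_1$ of length greater than
$\ell$, a contradiction.
\end{proof}

Let $\cO$ be the finite set of $\Gamma_0$-orbits of edges of the crossing
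graph.

\begin{defi}
A \emph{cluster} of type $o\in\cO$ is a connected component of the graph formed
by the edges in $o$ and their ends. Its carrier is the union of the carriers of
its hyperplanes.
\end{defi}

A type involves exactly two colours, and each hyperplane of either colour lies
in exactly one cluster of that type. As $\Gamma_0$ is normal, $\Gamma$ permutes
the colours, the types and the clusters. By Lemma \ref{lem:chain}, carriers of
clusters are quasiconvex, so Lemma \ref{lem:sep} applies to the set of
clusters.

Lemma \ref{lem:chain} also shows that the subgraph of the crossing graph
spanned by any two colours is a forest. A cluster containing two hyperplanes of
different colours must contain the unique path joining them in this forest.
Since distinct clusters have no edge in common,
\begin{equation}\label{eq:unique}
\text{two hyperplanes of different colours share at most one cluster.}
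\end{equation}

The following count is the main geometric step. The number of clusters
containing a given hyperplane may be huge compared with $\ell$, but it does not
enter the estimate.

\begin{lem}\label{lem:count}
Let $x_0,\dots,x_n$ be a geodesic, and let $H_j$ be dual to the edge
$[x_{j-1},x_j]$. For $i<j$, let $\nu_{ij}$ be the number of clusters containing
both $H_i$ and $H_j$. Then
\[ \nu_{ij}\leqslant h,\qquad
\sum_{i<j}\nu_{ij}\leqslant 3hn+\frac{2hn^2}{\ell}. \]
\end{lem}

\begin{proof}
For each $i$, let $i'$ be the first index after $i$ such that
$d(x_{i'},N(H_i))>3\delta$, with $i'=\infty$ if there is none.

Suppose first that $i<j<i'$. Then $N(H_i)$ comes within $3\delta$ of
$x_j\in N(H_j)$. By \eqref{eq:colour} the colours of $H_i$ and $H_j$ differ, so
$\nu_{ij}\leqslant1$. For each $j$ there are at most $h$ such indices $i$.
These pairs contribute at most $hn$ to the sum.

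Suppose now that $j\geqslant i'$, and let $S$ be a cluster containing $H_i$ and
$H_j$. Lemma \ref{lem:chain}, applied to the geodesic $x_i,\dots,x_j$, gives a
hyperplane $H'$ of $S$ with $d(x_{i'},N(H'))\leqslant3\delta$. Then
$H'\neq H_i$ and $d(H_i,H')\leqslant6\delta+1\leqslant\ell$, so these two
hyperplanes have different colours. By \eqref{eq:unique}, they determine $S$.
There are at most $h$ choices for $H'$, so $S$ belongs to a list of at most $h$
clusters which depends on $i$ but not on $j$. In particular
$\nu_{ij}\leqslant h$.

Each cluster in this list has two colours, and by \eqref{eq:colour} a colour
occurs at most $1+n/\ell$ times among $H_1,\dots,H_n$. Hence
$\sum_{j\geqslant i'}\nu_{ij}\leqslant2h(1+n/\ell)$. Summing over $i$ completes
the proof.
\end{proof}

We now turn clusters into vectors.

\begin{prop}\label{prop:vectors}
There are an integer $D\geqslant2$, a finite dimensional positive definite
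Hermitian space $E$ over $\FM$ with a linear isometric action of $\Gamma$, and
unit vectors $\eta_H\in E$ with $\eta_{\gamma H}=\gamma\eta_H$, such that:
\begin{enumerate}
\item[(a)] if $H$ and $H'$ cross, then
$D\ps{\eta_H}{\eta_{H'}}=-\ps{\tau_H}{\tau_{H'}}$;
\item[(b)] if $H_1,\dots,H_n$ are dual to the edges of a geodesic of length
$n\leqslant200D$, then
$\sum_{i\neq j}|\ps{\eta_{H_i}}{\eta_{H_j}}|^2\leqslant 1/100$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an integer $D>\max(\ell,\lambda|\cO|)$. By Lemma \ref{lem:sep}, there is a
subgroup $\Gamma_1\subset\Gamma_0$, normal and of finite index in $\Gamma$,
such that distinct hyperplanes, or distinct clusters, in the same
$\Gamma_1$-orbit have carriers more than $200D$ apart.

Let $o$ be a type, and let $\{A,B\}$ be an edge in $o$. Once the two colours of
$o$ are ordered, with $A$ of the first colour, the number
$z=-\ps{\tau_A}{\tau_B}$ does not depend on the edge. Consider the positive
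semidefinite matrix
\[ \begin{pmatrix}|z|&z\\ \bar z&|z|\end{pmatrix}, \]
with rows and columns indexed by these colours. If $H$ and $H'$ belong to
clusters of type $o$ which lie in the same $\Gamma_1$-orbit, let $K_o(H,H')$ be
the entry indexed by their colours. Otherwise put $K_o(H,H')=0$.

This defines a kernel on the finite set $\cH/\Gamma_1$, independent of the
ordering of the colours. It is positive semidefinite, since it consists of one
block of rank one for each $\Gamma_1$-orbit of clusters of type $o$. The sum
$\sum_oK_o$ is $\Gamma$-invariant and its diagonal entries are at most
$\lambda|\cO|<D$. Raising all the diagonal entries to $D$ gives a positive
definite $\Gamma$-invariant matrix $K$. Let $E$ be the space with basis
$(\eta_H)_{H\in\cH/\Gamma_1}$ and Gram matrix $K/D$, on which $\Gamma$ acts by
permuting the basis.

If $H\neq H'$ and $d(H,H')\leqslant200D$, the choice of $\Gamma_1$ ensures that
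$H$ and $H'$ are distinct in $\cH/\Gamma_1$, and that $K_o(H,H')$ vanishes
unless $H$ and $H'$ lie in the same cluster of type $o$. For a crossing pair,
by \eqref{eq:unique}, the only contribution comes from the orbit of the edge
$\{H,H'\}$ itself. This proves (a).

In the situation of (b), we get $|K(H_i,H_j)|\leqslant\lambda\nu_{ij}$ for
$i<j$. Lemma \ref{lem:count} then bounds the sum in (b) by
\[ \frac{2\lambda^2h}{D^2}\Big(3hn+\frac{2hn^2}{\ell}\Big)
\leqslant\lambda^2h^2\Big(\frac{1200}{D}+\frac{160000}{\ell}\Big)
<\frac1{100}. \qedhere \]
\end{proof}

We can now define the representation. The orthogonal sum $V=\FM^{p,1}\oplus E$
has exactly one negative direction. Let $\pi$ be the representation of $\Gamma$
on $V$ which is the sum of $\rho_0$ and of the action on $E$. Put
\[ e_H=\tau_H+\sqrt D\,\eta_H,\qquad
s_H(v)=v-\frac{2\ps v{e_H}}{D-1}\,e_H . \]
Since $\ps{e_H}{e_H}=D-1$, the map $s_H$ is an isometric involution of $V$. If
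$H$ and $H'$ cross, then $\ps{e_H}{e_{H'}}=0$ by (a), so $s_H$ and $s_{H'}$
commute.

For an edge path from $x$ to $y$ whose edges are dual to $H_1,\dots,H_n$, set
\[ P(x,y)=s_{H_1}\cdots s_{H_n}. \]
This product is unchanged if we remove a backtrack or push the path across a
square. As $X$ is simply connected, it depends only on $x$ and $y$. We have
$P(x,y)P(y,z)=P(x,z)$ and
$\pi(\gamma)P(x,y)\pi(\gamma)^{-1}=P(\gamma x,\gamma y)$. Therefore, given a
base vertex $x_0$, the formula
\begin{equation}\label{eq:rho}
\rho(\gamma)=P(x_0,\gamma x_0)\,\pi(\gamma)
\end{equation}
defines a representation of $\Gamma$ by isometries of $V$.

\begin{prop}\label{prop:growth}
Let $t\in\FM^{p,1}$ satisfy $\ps tt=-1$, and put $L=100D$. If
$d(x_0,\gamma x_0)=n$, then
\[ \cosh d\big([t],\rho(\gamma)[t]\big)\geqslant10^{\lfloor n/L\rfloor}. \]
\end{prop}

\begin{proof}
Put $q=\lfloor n/L\rfloor$. We may assume that $q\geqslant1$. Let
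$H_1,\dots,H_n$ be dual to the edges of a geodesic from $x_0$ to $\gamma x_0$,
and abbreviate the subscript $H_j$ to $j$. Write
\[ s_j\cdots s_1t=w_j+y_j,\qquad w_j\in\FM^{p,1},\quad y_j\in E, \]
so that $y_0=0$ and $\ps{w_j}{w_j}=-1-|y_j|^2$. By the reverse Cauchy--Schwarz
inequality,
\begin{equation}\label{eq:cs}
|\ps{w_j}{u}|\geqslant\sqrt{1+|y_j|^2}
\quad\text{for all $u\in\FM^{p,1}$ with $\ps uu=-1$.}
\end{equation}
Since $\ps t{\rho(\gamma)t}=\ps{w_n}{\rho_0(\gamma)t}$, it suffices to prove
that $|y_n|\geqslant10^q$.

The definition of $s_j$ gives $y_j=y_{j-1}+c_j\eta_j$, where
\[ -\frac{D-1}{2D}\,c_j=\frac{\ps{w_{j-1}}{\tau_j}}{\sqrt D}
+\ps{y_{j-1}}{\eta_j}. \]
Together with \eqref{eq:cs}, this yields
\begin{equation}\label{eq:step}
\sqrt{\frac{1+|y_{j-1}|^2}{D}}\leqslant
\frac{|c_j|}{2}+|\ps{y_{j-1}}{\eta_j}| .
\end{equation}

Let $I$ be an interval of at most $2L$ indices. By (b), the Gram matrix of
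$(\eta_j)_{j\in I}$ differs from the identity by a matrix of Hilbert--Schmidt
norm at most $1/10$. This difference and its strictly triangular parts thus
have operator norm at most $1/10$. Writing $\|\cdot\|$ for the $\ell^2$-norm on
$I$, we get, for all $a\in\FM^I$ and $y\in E$,
\begin{gather}
\tfrac9{10}\|a\|\leqslant\Big|\sum_{j\in I}a_j\eta_j\Big|
\leqslant\tfrac{11}{10}\|a\|, \label{eq:frame}\\
\big\|\big(\ps y{\eta_j}\big)_j\big\|\leqslant\tfrac{11}{10}|y|,\qquad
\Big\|\Big(\sum_{i\in I,\ i<j}a_i\ps{\eta_i}{\eta_j}\Big)_j\Big\|
\leqslant\tfrac1{10}\|a\|. \label{eq:bessel}
\end{gather}

For $1\leqslant k\leqslant q$, let $B_k$ be the block of indices
$(k-1)L<j\leqslant kL$, and let $\mu_k$ be the $\ell^2$-norm of
$(c_j)_{j\in B_k}$. Take the $\ell^2$-norm of \eqref{eq:step} over $B_1$. Since
$\sqrt{L/D}=10$, the second inequality in \eqref{eq:bessel} gives
$10\leqslant\mu_1/2+\mu_1/10$. Hence $\mu_1\geqslant16$.

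We show by induction that each $\mu_k$ is at least ten times the preceding one.
Assume that $\mu_i\geqslant10\mu_{i-1}$ for $2\leqslant i\leqslant k$. Applying
\eqref{eq:frame} to each of the first $k-1$ blocks, we find
\[ |y_{(k-1)L}|\leqslant\tfrac{11}{10}(\mu_1+\dots+\mu_{k-1})
\leqslant\tfrac18\mu_k . \]
Applying it to the interval $(k-1)L<i\leqslant j$, we then obtain
\begin{equation}\label{eq:lower}
|y_j|\geqslant\tfrac9{10}\mu_k-\tfrac18\mu_k\geqslant\tfrac34\mu_k
\quad\text{for } kL\leqslant j\leqslant\min\big(n,(k+1)L\big).
\end{equation}
Suppose that $k<q$. For $j\in B_{k+1}$ we have
\[ \ps{y_{j-1}}{\eta_j}=\ps{y_{(k-1)L}}{\eta_j}
+\sum_{(k-1)L<i<j}c_i\ps{\eta_i}{\eta_j}. \]
Take the $\ell^2$-norm of \eqref{eq:step} over $B_{k+1}$, using
\eqref{eq:lower} on the left and \eqref{eq:bessel}, with $I=B_k\cup B_{k+1}$,
on the right. The result is
\[ \tfrac{15}{2}\mu_k\leqslant\tfrac12\mu_{k+1}+\tfrac{11}{80}\mu_k
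+\tfrac1{10}(\mu_k+\mu_{k+1}). \]
Thus $\mu_{k+1}\geqslant10\mu_k$, which completes the induction. Finally,
\eqref{eq:lower} with $k=q$ gives
$|y_n|\geqslant\frac34\cdot16\cdot10^{q-1}\geqslant10^q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The orbit map of $\rho$ is Lipschitz for a word metric on $\Gamma$, and the map
$\gamma\mapsto\gamma x_0$ is a quasi-isometry. Proposition \ref{prop:growth}
therefore shows that the orbit map is a quasi-isometric embedding. So the
action is convex cocompact, and in particular its kernel is finite.

Assume that $\FM=\CM$. Adding a positive definite summand to a representation
does not change its K\"ahler class, as one sees by choosing the orbit in the
original hyperbolic subspace. Hence $\kappa(\pi)=\kappa(\rho_0)$.

To compare $\rho$ with $\pi$, let $W$ be the right-angled Coxeter group of the
crossing graph, on which $\Gamma$ acts by permuting the generators. The
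involutions $s_H$ and the representation $\pi$ define a representation of
$W\rtimes\Gamma$ on $V$. The definition of $P(x,y)$ and formula \eqref{eq:rho}
already make sense in $W\rtimes\Gamma$. Thus $\rho$ and $\pi$ are the
compositions of this representation with two homomorphic sections of the
projection $W\rtimes\Gamma\to\Gamma$.

A finitely generated Coxeter group acts on its contractible Davis complex with
finite stabilizers and contractible quotient \cite{davis}, so it has the real
homology of a point. The same holds for $W$, which is a direct limit of such
groups. By the Hochschild--Serre spectral sequence, the projection induces an
isomorphism in real cohomology. Both sections induce its inverse, and so
$\kappa(\rho)=\kappa(\pi)$.

It remains to remove the finite kernel, for either field. By Theorem
\ref{th:sep} applied to the trivial subgroup, this kernel injects into a finite
quotient of $\Gamma$. Adding to $V$ the regular representation of that quotient
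makes the action on hyperbolic space faithful, and changes neither the orbit of
$[t]$ nor the K\"ahler class.
\end{proof}

\section{Right-angled polytopes and proof of the corollaries}

We first produce representations to which Theorem \ref{main} applies and whose
K\"ahler class is not zero. Both corollaries will then follow.

Let $T$ be one of the following triangulations of the unit sphere
$\mathbb S^{n-1}$. For $n=4$, it is the boundary of the regular $600$-cell. For
$n=3$, it is obtained from the regular icosahedron by cutting each face into
four triangles at the midpoints of the edges, and projecting radially.

In both cases $T$ is dual to a compact right-angled polytope of $\HM^n_\RM$.
For $n=4$ this is the right-angled $120$-cell. For $n=3$, Andreev's theorem
(see \cite[Chapter 6]{davis}) reduces the claim to checking that every
$3$-cycle bounds a face and that every $4$-cycle has a diagonal. Both
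properties follow from three observations. The midpoints span the line graph of
the dodecahedron, which has no $4$-cycle and whose $3$-cycles bound faces. The
neighbours of an original vertex form an induced pentagon of midpoints. Two
original vertices have at most one common neighbour.

Let $W_T$ be the reflection group of this polytope. It has one generator for
each vertex of $T$, and adjacent generators commute. It acts properly and
cocompactly on its Davis complex $X$, a CAT(0) cube complex. The stabilizer of
a hyperplane of $X$ is conjugate to the subgroup generated by a \emph{star},
that is, by a vertex of $T$ and its neighbours \cite{davis}.

\begin{prop}\label{prop:polytope}
There are a torsion-free subgroup $\Gamma$ of finite index in $W_T$ and a
representation $\rho_0:\Gamma\to SU(1,1)$ which is trivial on all hyperplane
stabilizers and satisfies $\kappa(\rho_0)\neq0$.
\end{prop}

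\begin{proof}
All edges of $T$ have spherical length at most $\pi/5$, and $T$ contains a
regular decagon $v_0,\dots,v_9$ running along a great circle. For $n=3$, this
is an equator of the icosidodecahedron formed by the midpoints. If $v_i$ and
$v_j$ lie in a common star, they are at spherical distance at most $2\pi/5$, so
$i$ and $j$ differ by at most $2$ modulo $10$.

Let $W_5$ be the group generated by the reflections $r_0,\dots,r_4$ in the
successive sides of a right-angled pentagon in $\HM^1_\CM$. Send $v_{2i}$ and
$v_{2i+1}$ to $r_i$, and every other vertex of $T$ to the identity. By the
preceding remark, the images of the vertices of any star commute with each
other. We thus obtain a homomorphism $\varphi:W_T\to W_5$ under which every
hyperplane stabilizer has finite image.

Let $\Sigma\subset W_5$ be a torsion-free, orientation preserving subgroup of
finite index. It is a closed surface group, and its inclusion in $PU(1,1)$
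lifts to $SU(1,1)$ because its Euler number is even. Let $\Gamma$ be a
torsion-free subgroup of finite index in $\varphi^{-1}(\Sigma)$, and let
$\rho_0$ be the composition of $\varphi$ with this lift. As $\Sigma$ is
torsion-free, $\rho_0$ is trivial on the hyperplane stabilizers in $\Gamma$.

To evaluate $\kappa(\rho_0)$, let $W_{10}$ be the reflection group of a
right-angled hyperbolic decagon, and let $\iota:W_{10}\to W_T$ send its
generators to $v_0,\dots,v_9$. Choose an orientation preserving homeomorphism
from this decagon to the pentagon, taking sides $2i$ and $2i+1$ to the two
halves of side $i$. It extends to a $\varphi\iota$-equivariant map between the
tiled planes. Since $\varphi\iota$ sends each generating reflection to a
reflection, this map preserves orientation on every tile.

Let $\Sigma'$ be a torsion-free, orientation preserving subgroup of finite
index in $\iota^{-1}(\Gamma)$. Our map descends to a map of positive degree
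between the closed surfaces with fundamental groups $\Sigma'$ and $\Sigma$. The
value of $\iota^*\kappa(\rho_0)$ on the fundamental class of $\Sigma'$ is this
degree times the area of $\HM^1_\CM/\Sigma$, which is not zero.
\end{proof}

\noindent\textit{Proof of the corollaries.}
For Corollary \ref{cor:real}, apply Theorem \ref{main} with $\FM=\RM$, $p=0$
and $\rho_0$ trivial. The group acts properly and cocompactly on a closed
convex subset of $\HM^m_\RM$, and such a subset is a proper CAT($-1$) space.

For Corollary \ref{cor:complex}, take $\Gamma$ and $\rho_0$ from Proposition
\ref{prop:polytope}, and put $M=\HM^n_\RM/\Gamma$. Theorem \ref{main} gives a
faithful convex cocompact action $\rho$ on $\HM^m_\CM$ with
$\kappa(\rho)\neq0$. As $\Gamma$ is torsion-free, the quotient is an aspherical
manifold homotopy equivalent to $M$. It is K\"ahler--Einstein with negative
scalar curvature, so its real first Chern class is a nonzero multiple of
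$\kappa(\rho)$.

More generally, for any representation of $\Gamma$ in $PU(m,1)$, the K\"ahler
class is a fixed multiple of an integral class, namely the first Chern class of
the pull-back of $T\HM^m_\CM$ by an equivariant map. It is therefore constant
under deformation. It vanishes if the representation preserves a totally real
totally geodesic subspace, because the K\"ahler form restricts to zero there.
This proves the last assertion. \qed

\end{document}
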